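# Design Recovers the Degrees of Freedom Lost to Regression Adjustment

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a fixed number of covariates, rerandomization adds nothing asymptotically to optimal regression adjustment. We show that design does matter when the number of covariates $K$ is proportional to the sample size $n$. Covariates and potential outcomes are fixed, each unit is treated with probability one half, and the benchmark is the variance of perfect blocking. We prove three results. (a) Under complete randomization, or rerandomization with acceptance probability $e^{-o(n)}$, every estimator inflates the benchmark asymptotically by at least $1/(1-K/n)$ in the worst case. (b) If all leverage scores are at most a small $\kappa$, a new design with an exactly unbiased estimator matches the benchmark up to terms of order $\kappa^2\log(1/\kappa)$. This holds in finite samples, for all potential outcomes. (c) If the leverage scores are nearly equal and $K/n\to\alpha\in(0,1)$, the optimal inflation factor is strictly below $1/(1-\alpha)$ and at most $\min(\pi/2,\,1+C\alpha^2)$. Neither the constant $\pi/2$ nor the order $\alpha^2$ can be improved. We also give central limit theorems and conservative confidence intervals with proportionally many covariates.

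## 1. Introduction

Fisher gave two ways to use covariates in an experiment: block on them beforehand (Fisher, 1926), or adjust for them afterwards by analysis of covariance (Fisher, 1935). Both have modern versions that need no outcome model. Rerandomization extends blocking to general covariates (Morgan and Rubin, 2012; Li et al., 2018), and the estimator of Lin (2013) answers the objections of Freedman (2008) to adjustment.

Li and Ding (2020) studied the combination with a fixed number of covariates. They found that the designer contributes nothing asymptotically once the analyzer has the same covariates and adjusts optimally. By analogy with blocking and post-stratification (Miratrix et al., 2013), they suggested that design might regain an advantage with many covariates, and left this open.

Later work has mostly treated the two stages separately. In the analysis stage, Lei and Ding (2021), Chang et al. (2024) and Lu et al. (2025) extended adjustment to growing $K$. The fixed-dimensional variance is attainable when $K=o(n)$, but extra terms appear when $K$ is proportional to $n$. Abadie et al. (2025) derived exact variances for leave-one-out adjustment. In the design stage, Wang and Li (2022) showed that rerandomization reaches the precision of perfect balance when $K=o(\log n)$. The Gram–Schmidt walk (Harshaw et al., 2024; Chatterjee et al., 2023; Cytrynbaum, 2026) and the cube method (Davezies et al., 2024) accommodate many more covariates. With unadjusted estimators, however, their variances still depend on the part of the outcome that the covariates explain.

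This leaves three questions. First, can a better estimator avoid the cost of many covariates? We show that none can under complete randomization, or under any rerandomization for which rejection sampling is feasible.

Second, can the designer and analyzer avoid it together? Our main result shows that they can, to first order in the leverage. The designer generates the assignment jointly with a weight vector that is exactly orthogonal to the covariates, and the analyzer uses this vector as an instrument. To our knowledge, no earlier strategy has been shown to avoid the first-order cost with $K$ proportional to $n$ and arbitrary fixed potential outcomes.

Third, is randomization-based inference still possible? We prove asymptotic normality and give a conservative variance estimator under heterogeneous effects.

Several ingredients have precedents. Martingale rounding underlies the cube method (Deville and Tillé, 2004) and the Gram–Schmidt walk (Bansal et al., 2019). Our state-dependent increments resemble those of Montanari (2019). Gaussian rounding and its constant $\pi/2$ are due to Goemans and Williamson (1995) and Nesterov (1998). Guo et al. (2025) and Thiyageswaran et al. (2026) used it to construct designs. Borusyak et al. (2026) optimized a design and an instrument jointly in spillover experiments.

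Section 2 sets up the problem and Section 3 gives the lower bound. Sections 4 and 5 construct the designs, and Section 6 quantifies the gain from the designer. Section 7 treats inference and Section 8 discusses limitations. All proofs are in the Supplementary Material.

## 2. Framework and notation

Unit $i=1,\dots,n$ has fixed potential outcomes $Y_i(1)$ and $Y_i(0)$. Put $\mu_i=\{Y_i(1)+Y_i(0)\}/2$ and $\tau_i=Y_i(1)-Y_i(0)$. Let $\boldsymbol\tau$ be the vector of the $\tau_i$. The estimand is their average $\tau$. Code treatment by $S_i=1$ and control by $S_i=-1$. The observed outcome vector is $Y=\mu+\boldsymbol\tau\circ S/2$, where $\circ$ is the entrywise product. We write $\|\cdot\|$ for the Euclidean and operator norms.

### 2.1. The benchmark for regression adjustment

Let $X$ be a full-rank $n\times(K+1)$ matrix containing an intercept and $K$ covariates. Let $H$ be its hat matrix and $P=I-H$. The leverage scores are $h_i=H_{ii}$, and $\kappa<1$ denotes an upper bound on them. With residuals $e=P\mu$, define
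$$V_*=\frac4{n^2}\sum_{i=1}^n\frac{e_i^2}{1-h_i}.\tag{1}$$
If $X$ encodes blocks of even sizes, $V_*$ is exactly the variance of the difference in means when half of each block is treated. For fixed $K$ and equal groups, $nV_*$ is asymptotically the optimal variance $V_{\tau\tau}(1-R^2_{\tau,w})$ of Li and Ding (2020).

### 2.2. Strategies for design and analysis

A *strategy* is a design together with an estimator. The design is a distribution, depending only on $X$, for $S$ and any auxiliary random variables. The estimator is any function of these and $Y$.

**Definition 1.** A strategy has *guarantee* $(\rho,\lambda)$ if, for all potential outcomes,
$$\mathbb E(\hat\tau-\tau)^2\le\rho V_*+\lambda\|\boldsymbol\tau\|^2/n^2 .$$
Along a sequence of covariate matrices, the *inflation factor* $\rho$ is *attainable* if some strategies have guarantees $(\rho+o(1),o(n))$. Let $\rho^*$ be the infimum of the attainable factors.

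The estimator $\hat\tau\equiv0$ has guarantee $(0,n)$, which explains the requirement $\lambda=o(n)$.

**Definition 2.** A square-integrable random vector $W$ is an *instrument* for $S$ if $\mathbb E(W_iS_i)=1$ for all $i$, and $(S,W)$ has the same law as $(-S,-W)$. It is *balanced* if $X'W=0$.

Under this definition each unit is treated with probability $1/2$. Write $\Sigma=\operatorname{Cov}(W)$ and $\Gamma=\operatorname{Cov}(W\circ S)$.

**Proposition 1.** For any instrument, $\hat\tau_W=2W'Y/n$ is unbiased, and
$$\operatorname{Var}(\hat\tau_W)=\frac{4}{n^2}\,\mu'\Sigma\mu+\frac1{n^2}\,\boldsymbol\tau'\Gamma\boldsymbol\tau .\tag{2}$$
If the instrument is balanced, then $\mu'\Sigma\mu=e'\Sigma e$.

The choice $W=S$ gives the Horvitz–Thompson estimator. It has a finite $\rho$ only if $X'S=0$ almost surely, which is generally impossible. So design alone does not suffice.

## 3. Limits of regression adjustment under rerandomization

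The next bound is a minimax form of the classical loss from imbalance in the Gaussian linear model (see Atkinson, 2002).

**Theorem 1.** Every strategy with guarantee $(\rho,\lambda)$ satisfies
$$\rho\,\mathbb E(S'PS)\ge n-2(n\lambda)^{1/2}.$$

Since $S'PS\le n$, we always have $\rho^*\ge1$. Standard designs lose more.

**Corollary 1.** Let $r=n-K-1$. In a completely randomized experiment (CRE), $\mathbb E(S'PS)\le rn/(n-1)$. If a CRE with $\lfloor n/2\rfloor$ treated units is rerandomized by any criterion with acceptance probability $p_a$, then
$$\mathbb E(S'PS)\le r+2(rD)^{1/2}+2D,\qquad D=\log\{(n+1)/p_a\}.$$
Hence, if $K/n\to\alpha<1$, no estimator attains a factor below $1/(1-\alpha)$ under the CRE or under rerandomization with $p_a=e^{-o(n)}$.

The corollary covers nonlinear, biased and cross-fitted estimators.

## 4. Iterated rounding

### 4.1. The design

To *round* a number $x$ to $\pm b$, leave it unchanged if $|x|\ge b$. Otherwise replace it by $b$ with probability $(1+x/b)/2$, and by $-b$ with the remaining probability. Define
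$$A=P\operatorname{diag}\{(1-h_i)^{-1}\}.$$
This matrix has unit diagonal and satisfies $X'A=0$. Given barriers $0=b_0<b_1<\dots<b_L=1$, the design has the following steps.

- (S1) Set $w^{(0)}=0$.
- (S2) For $k=1,\dots,L$, round the coordinates of $w^{(k-1)}$ independently to $\pm b_k$. Let $\xi^{(k)}$ be the vector of changes, and set $w^{(k)}=w^{(k-1)}+A\xi^{(k)}$.
- (S3) If $|w_i^{(L-1)}|\le1$, set $S_i=w_i^{(L-1)}+\xi_i^{(L)}$. Otherwise draw $S_i\in\{-1,1\}$ independently with mean $1/w_i^{(L-1)}$.
- (S4) Run the experiment with assignment $S$, and give $W=w^{(L)}$ to the analyzer.

Each round requires one least squares fit and rerandomizes a provisional assignment. Later rounds change fewer signs, and so create less new imbalance.

**Proposition 2.** The vector $W$ is a balanced instrument. With $v_i=\sum_k\mathbb E(\xi_i^{(k)})^2$,
$$\Sigma=A\operatorname{diag}(v)A',\qquad e'\Sigma e=\sum_i\frac{v_ie_i^2}{(1-h_i)^2}.\tag{3}$$

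Formula (3) is exact for every $X$. It reduces a bound over all outcome vectors to $n$ scalar bounds.

#### 4.1.1. Special case: one round

If $L=1$, the design is Bernoulli randomization, and $\hat\tau_W$ is a leave-one-out adjusted estimator (compare Wu and Gagnon-Bartsch, 2018; Abadie et al., 2025). Here $v_i=1$, so each term of (1) is inflated by $1/(1-h_i)$. To remove the inflation we need $v_i\approx1-h_i$.

### 4.2. Attaining the benchmark

We use the barriers
$$b_k=(1-2^{-k})/(1-2^{-L}).\tag{4}$$

**Theorem 2.** There are universal constants $\kappa_0>0$ and $C$ with the following property. Suppose $\max_ih_i\le\kappa\le\kappa_0$. For some $L\le\log_2(1/\kappa)$ depending only on $\kappa$, iterated rounding with barriers (4) makes $\hat\tau_W$ unbiased, and for all potential outcomes
$$\bigl|\operatorname{Var}(\hat\tau_W)-V_*\bigr|\le C\kappa^2\log(1/\kappa)\left(V_*+\frac{\|\boldsymbol\tau\|^2}{n^2}\right).$$

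The proof specifies $L$. The theorem needs no large-sample approximation, moment condition or outcome model, and the bound does not involve the explained part $H\mu$.

For comparison, the Gram–Schmidt walk bound of Harshaw et al. (2024) with orthonormalized covariates is
$$\frac4{n^2}\left\{\frac{\|e\|^2}{\phi}+\frac{\kappa\|H\mu\|^2}{1-\phi}\right\},\qquad0<\phi<1.$$
When $\|H\mu\|$ is comparable to $\|e\|$, its relative excess is of order $\kappa^{1/2}$ at the best $\phi$.

The logarithm in Theorem 2 can be removed at the price of weaker control of the second term.

**Theorem 3.** Suppose $\max_ih_i\le\kappa\le\kappa_0$. A modification of the last round gives an unbiased strategy with guarantee $(1+C\kappa^2,\lambda_n)$. For fixed $\kappa$, $\lambda_n/n\to0$ uniformly in $X$.

## 5. A Gaussian design for arbitrary leverage

Let $\Sigma$ be any covariance matrix with all $\Sigma_{ii}\ge\pi/2$. Draw $W\sim\mathcal N(0,\Sigma)$ and set $S_i=\epsilon_i\operatorname{sign}(W_i)$. Here the $\epsilon_i$ are independent signs, independent of $W$, with means $\pi_i=\{\pi/(2\Sigma_{ii})\}^{1/2}$. Unlike a design that keeps only the signs, this strategy also uses the latent vector in the estimator.

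**Theorem 4.**

(i) The vector $W$ is an instrument, and $\|\Gamma\|\le2\|\Sigma\|$.

(ii) Conversely, let $\Sigma$ be any covariance matrix. Suppose a strategy is unbiased for all potential outcomes and has variance at most $4\mu'\Sigma\mu/n^2$ whenever $\boldsymbol\tau=0$. Then $\Sigma_{ii}\ge1$ for all $i$.

Up to the factor $\pi/2$, the diagonal is therefore the only obstacle to a quadratic variance bound. To apply this to (1), let
$$\Sigma_*=P\operatorname{diag}\{(1-h_i)^{-1}\}P,\qquad\omega=\min_i(\Sigma_*)_{ii}.$$

**Corollary 2.** The Gaussian design with $\Sigma=\pi\Sigma_*/(2\omega)$ has guarantee
$$\left(\frac{\pi}{2\omega},\ \frac{\pi}{\omega(1-\kappa)}\right).$$
No unbiased strategy has $\rho<1/\omega$. Moreover,
$$\max\left\{1-\kappa^2,\ \frac{1-\kappa}{1-\min_ih_i}\right\}\le\omega\le1.$$

## 6. Gains from the designer

**Condition 1.** For some $\alpha\in(0,1)$, $\max_i|h_i-\alpha|\to0$ as $n\to\infty$.

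This condition implies $K/n\to\alpha$. It holds for blocks of equal size, and almost surely for independent Gaussian covariate vectors with $K/n\to\alpha$.

**Theorem 5.** Under Condition 1, with a universal constant $C$,
$$1\le\rho^*\le\min\left[1+C\alpha^2,\ \ \frac\pi2,\ \ \frac1{1-\alpha}\left\{1-\frac{\alpha}{4\log(8/\alpha)}\right\}\right].\tag{5}$$
The first two upper bounds are sharp in the following sense.

(i) For blocks of odd size $1/\alpha$, $\rho^*\ge1/(1-\alpha^2)$.

(ii) For Gaussian covariates, almost surely,
$$\rho^*\ge\left\{\frac{1-(1-\alpha)^{1/2}}{(2/\pi)^{1/2}+(1-\alpha)^{1/2}}\right\}^2,$$
and the right side tends to $\pi/2$ as $\alpha\to1$.

Compare (5) with the lower bound $1/(1-\alpha)$ of Corollary 1. The third bound shows that the designer has a strictly positive gain at every $\alpha$, whatever the analyzer would have done under the CRE. The first shows that the designer removes the entire first-order loss for small $\alpha$. The second shows that the gain is unbounded as $\alpha\to1$. At $\alpha=0.9$, the factor falls from at least $10$ to at most $1.58$.

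## 7. Estimating the sampling distribution

In this section the design is that of Theorem 2 or of Corollary 2. The matrix $\Sigma$ depends only on $X$. It is explicit for the Gaussian design, and can be evaluated by simulating the design for iterated rounding.

**Proposition 3.** The matrix $\Sigma\circ\mathbb E(SS')-\Gamma$ is positive semidefinite. Hence $4Y'\Sigma Y/n^2$ has expectation at least $\operatorname{Var}(\hat\tau_W)$.

For inference we normalize the estimator, so that a common shift in the effects does not change its error. Let
$$\hat\tau_{\rm IV}=\frac{2W'Y}{W'S},\qquad\hat V=\frac4{n^2}(Y-\hat\tau_{\rm IV}S/2)'\,\Sigma\,(Y-\hat\tau_{\rm IV}S/2).$$
This estimator is the treatment coefficient in the instrumental variable fit of $Y$ on the treatment and $X$, with instruments $(W,X)$. Put $t_i=\tau_i-\tau$ and $V=(4e'\Sigma e+t'\Gamma t)/n^2$.

**Condition 2.** The bound $\kappa$ is fixed. As $n\to\infty$, $\|t\|=O(\|e\|)$ and $\max_i(|e_i|+|t_i|)/\|e\|\to0$.

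**Theorem 6.** Under Condition 2, $(\hat\tau_{\rm IV}-\tau)/V^{1/2}$ converges in distribution to $\mathcal N(0,1)$, and $\hat V/V\ge1+o_P(1)$. If the effects are constant, then $\hat V/V\to1$ in probability.

Wald intervals are thus asymptotically conservative, and asymptotically exact under constant effects. The Gaussian design also gives an exact test. Under the hypothesis $\tau_i\equiv\tau_0$, the vector $\mu=Y-\tau_0S/2$ is known, and $W'\mu$ has exactly the distribution $\mathcal N(0,\mu'\Sigma\mu)$.

## 8. Discussion

With proportionally many covariates, design and analysis are no longer substitutes. Together they attain a precision that neither attains alone.

The results have limits. Treatment probabilities are one half, and group sizes are random. The constants in Theorems 2 and 3 are not optimized, so at moderate leverage only the explicit bounds in (5) give numerical guarantees. The exact value of $\rho^*$ at a given $\alpha$ remains open.

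Both the second term of (2) and the conservativeness of $\hat V$ involve all effect heterogeneity, including the part explained by the covariates. For the variance, some such dependence is unavoidable when $K+1>n/2$ and the covariates are generic, because one arm then has too few units to determine a linear function. Whether it can be avoided for smaller $K$ is a natural next question.

---

# Supplementary Material

Appendix A1 proves the lower bounds, Appendix A2 analyzes iterated rounding, Appendix A3 treats the Gaussian design and Theorem 5, and Appendix A4 proves the results on inference. Constants $C$ may change between lines and are universal unless stated otherwise.

## A1. Variance formula and lower bounds

**Proof of Proposition 1.** Put $\Psi=\sum_i\tau_i(W_iS_i-1)$. Then $\hat\tau_W-\tau=(2W'\mu+\Psi)/n$, and both terms have mean zero. Under $(S,W)\mapsto(-S,-W)$ the first term is odd and the second is even, so they are uncorrelated. If $X'W=0$, then $W'\mu=W'e$. ∎

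**Proof of Theorem 1.** Draw $\mu\sim\mathcal N(0,P+\nu H)$ and, independently, a constant effect $\tau\sim\mathcal N(0,u)$. Since $\mathbb Ee_i^2=1-h_i$, the guarantee bounds the average risk by $(4\rho+\lambda u)/n$.

Given the design variables and $\tau$, we have $Y\sim\mathcal N(\tau S/2,P+\nu H)$. The posterior variance of $\tau$ is therefore $\{1/u+S'(P+H/\nu)S/4\}^{-1}$. Let $J=\mathbb E(S'PS)$. Jensen's inequality and $\nu\to\infty$ give
$$\rho\ge\frac n{J+4/u}-\frac{\lambda u}4 .$$
If $J=0$, letting $u\to\infty$ forces $\lambda\ge n$, and the claim holds. Otherwise the right side is at least $n/J-4n/(J^2u)-\lambda u/4$, whose supremum over $u$ is $\{n-2(n\lambda)^{1/2}\}/J$. ∎

**Proof of Corollary 1.** Under the CRE with group sizes $n_1$ and $n_0$, $P\,\mathbb E(SS')P=cP$ with $c=4n_1n_0/\{n(n-1)\}\le n/(n-1)$. This proves the first bound.

Under rerandomization each assignment has probability at most $e^D2^{-n}$. For independent fair signs $\tilde S$, a standard Gaussian vector $G$ and $0<\gamma<1/2$,
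$$\mathbb Ee^{\gamma\tilde S'P\tilde S}=\mathbb Ee^{(2\gamma)^{1/2}G'P\tilde S}\le\mathbb Ee^{\gamma G'PG}=(1-2\gamma)^{-r/2}.$$
Jensen's inequality then gives
$$\gamma J\le D-\tfrac r2\log(1-2\gamma)\le D+r\gamma+\frac{r\gamma^2}{1-2\gamma}.$$
Optimize over $\gamma$, and apply Theorem 1. ∎

## A2. Iterated rounding

Let $\mathcal F_k$ be generated by the first $k$ rounds. Given $\mathcal F_{k-1}$, the $\xi_i^{(k)}$ are independent, centered and bounded by $2$, with variances
$$s_{ik}=\{b_k^2-(w_i^{(k-1)})^2\}_+ .$$
Put $B=A-I$ and $\eta^{(k)}=B\xi^{(k)}$. Then $B_{ii}=0$, and $B_{ij}=-H_{ij}/(1-h_j)$ for $j\ne i$. Since $\sum_{j\ne i}H_{ij}^2=h_i(1-h_i)$,
$$\|A\|,\|B\|\le\frac1{1-\kappa},\qquad|B_{ij}|\le\frac\kappa{1-\kappa},\qquad\sum_jB_{ij}^2,\ \sum_jB_{ji}^2\le\frac\kappa{(1-\kappa)^2}.\tag{A1}$$

For the last round, abbreviate $w=w^{(L-1)}$, $\xi=\xi^{(L)}$, $\eta=\eta^{(L)}$ and $s_i=s_{iL}$. Define
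$$\chi_i=1(|w_i|\le1),\qquad m_i=\mathbb E(S_i\mid\mathcal F_{L-1}),\qquad\zeta_i=S_i-m_i,\qquad q_i=1-m_i^2 .$$
Thus $m_i=w_i$ if $\chi_i=1$, and $m_i=1/w_i$ otherwise. Also $\xi_i=\chi_i\zeta_i$.

### A2.1. Lemmas

**Lemma A1.** We have $\mathbb E(W_iS_i\mid\mathcal F_{L-1})=1$ and
$$\Sigma_{ii}=1+\mathbb E(w_i^2-1)_++\sum_jB_{ij}^2\,\mathbb Es_j .\tag{A2}$$
Moreover,
$$\operatorname{Var}(\Psi\mid\mathcal F_{L-1})=\sum_i\tau_i^2(w_i^2-1)_++\sum_js_j\{B'(\boldsymbol\tau\circ m)\}_j^2+\sum_{i\ne j}\bigl(\tau_i^2B_{ij}^2q_is_j+\tau_i\tau_jB_{ij}B_{ji}s_is_j\bigr).\tag{A3}$$
The last sum is at most $2\sum_{i,j}\tau_i^2B_{ij}^2s_j$.

**Proof.** Write $W_i=(w_i+\xi_i)+\eta_i$, where $|w_i+\xi_i|=\max(1,|w_i|)$. Given $\mathcal F_{L-1}$, the variable $\eta_i$ is centered and independent of $\zeta_i$. This gives (A2). Considering the two values of $\chi_i$ gives
$$W_iS_i-1=(1-\chi_i)w_i\zeta_i+m_i\eta_i+\zeta_i\eta_i .\tag{A4}$$
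Each term is conditionally centered. After multiplication by $\tau_i$ and summation, the three terms are respectively linear in the $\zeta_j$ with $\chi_j=0$, linear in those with $\chi_j=1$, and quadratic without diagonal. They are conditionally uncorrelated, and their variances are the three sums in (A3). The final bound uses $2|xy|\le x^2+y^2$ and $s_i,q_i\le1$. ∎

For the barriers (4), let $g_k=b_k-b_{k-1}$, so that $g_{k+1}=g_k/2$. Define the overshoot $x_{ik}=(|w_i^{(k)}|-b_{k+1})_+$ for $0\le k<L$.

**Lemma A2.** There is a universal $C_0\ge1$ such that, if $p\ge8$ and $g_L\ge C_0p\kappa$, the following hold for all $i$ and $k$.

(a) $\|s_{ik}\|_{L^p}\le3g_k$ and $\|\eta_i^{(k)}\|_{L^p}\le(g_kg_L)^{1/2}/4$.

(b) $\mathbb Ex_{ik}^d\le2^{-p}g_L^d$ for $d=1,2$.

(c) $\|a'w^{(k)}\|_{L^4}\le C\|a\|$ for every fixed vector $a$.

**Proof.** The hypothesis implies $\kappa\le1/8$. The rounded value of $w_i^{(k-1)}$ has modulus $b_k+x_{i,k-1}$, so
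$$b_k-|\eta_i^{(k)}|\le|w_i^{(k)}|\le b_k+x_{i,k-1}+|\eta_i^{(k)}| .\tag{A5}$$

(a) We use Bernstein's inequality in moment form (Boucheron et al., 2013, Chapter 2). A sum of independent centered variables, each bounded by $\beta$ and with total variance $\sigma^2$, has $L^p$ norm at most $C(p^{1/2}\sigma+p\beta)$.

Initially $s_{i1}=b_1^2\le g_1$. Suppose $\|s_{jk}\|_{L^p}\le3g_k$ for all $j$. By (A1) and Minkowski's inequality, the conditional variance $\sum_jB_{ij}^2s_{jk}$ of $\eta_i^{(k)}$ has $L^p$ norm at most $C\kappa g_k$. Applying Bernstein's inequality conditionally gives
$$\|\eta_i^{(k)}\|_{L^p}\le C\{(p\kappa g_k)^{1/2}+p\kappa\}\le(g_kg_L)^{1/2}/4,$$
provided $C_0$ is large enough. For $k<L$ the right side is at most $g_{k+1}/2$. By (A5),
$$s_{i,k+1}\le2(b_{k+1}-|w_i^{(k)}|)_+\le2(g_{k+1}+|\eta_i^{(k)}|),$$
which completes the induction.

(b) We have $x_{i0}=0$, and (A5) gives $x_{ik}\le x_{i,k-1}+(|\eta_i^{(k)}|-g_{k+1})_+$. Use $(|y|-g)_+^d\le g^{d-p}|y|^p$ and part (a) to get
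$$\|(|\eta_i^{(k)}|-g_{k+1})_+\|_{L^d}\le g_{k+1}2^{-p/d}(g_L/g_k)^{p/(2d)}\le2^{-p/d}g_L\cdot\frac{g_L}{g_k}.$$
The last step uses $p/(2d)\ge2$. Now sum over $k$, using $\sum_{k<L}g_L/g_k\le1$.

(c) Put $\tilde a=A'a$. Since $s_{jk}\le1$ and $\mathbb Es_{jk}\le3g_k$,
$$\mathbb E(\tilde a'\xi^{(k)})^4\le3\,\mathbb E\Bigl(\sum_j\tilde a_j^2s_{jk}\Bigr)^2+4\sum_j\tilde a_j^4\,\mathbb Es_{jk}\le Cg_k\|a\|^4 .$$
The sum of $g_k^{1/4}$ over $k$ is bounded. ∎

**Lemma A3.** Suppose $\kappa\le1/2$, $\Sigma=A\operatorname{diag}(v)A'$ with $v_i\ge0$, and $1\le\Sigma_{ii}\le1+\Delta\le2$ for all $i$. Then $|v_i-(1-h_i)|\le C(\Delta+\kappa^2)$.

**Proof.** We have $\Sigma_{ii}=v_i+\sum_jB_{ij}^2v_j$. Hence all $v_j\le2$, and (A1) gives $v_j=1+O(\Delta+\kappa)$. Substituting back,
$$\sum_jB_{ij}^2v_j=h_i(1-h_i)\{1+O(\Delta+\kappa)\}=h_i+O(\Delta+\kappa^2).\qquad∎$$

The last lemma controls dependence between units. Generate all randomness from a standard Gaussian vector $G$. Call a family of random vectors $f\in\mathbb R^n$ *stable* if, for each $\delta>0$, there are a constant $\Lambda$, common to the family, and $\Lambda$-Lipschitz functions $\tilde f$ of $G$ such that
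$$\max_i\|f_i-\tilde f_i\|_{L^2}\le\delta .$$
Stability is preserved by coordinatewise maps with a common Lipschitz constant. By truncation and uniform approximation, it is also preserved by a fixed continuous coordinatewise map of polynomial growth when all moments of the $f_i$ are uniformly bounded.

**Lemma A4.** For fixed barriers and fixed $\kappa<1$, the vectors $w^{(k)}$ and $S$ are stable, uniformly over $n$ and $X$. All moments of $w_i^{(k)}$ are uniformly bounded.

**Proof.** Constants here may depend on $\kappa$ and $L$. The moment bound follows from (A1) and conditional Hoeffding inequalities.

Write $\xi_i^{(k)}=\varphi_k(w_i^{(k-1)},U_{ik})$, where $U_{ik}=\Phi(G_{ik})$ is uniform and
$$\varphi_k(x,u)=b_k\operatorname{sign}(\bar x/b_k+1-2u)-\bar x .$$
Here $\bar x$ is $x$ clipped to $[-b_k,b_k]$. We have $\int_0^1|\varphi_k(x,u)-\varphi_k(y,u)|\,du\le2|x-y|$. Extend $\varphi_k$ periodically in $u$, and for $0<\gamma<1$ put
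$$\tilde\varphi_k(x,u)=\gamma^{-1}\int_0^\gamma\varphi_k(x,u+z)\,dz .$$
This function is $C/\gamma$-Lipschitz and integrates to zero in $u$. For each $x$, it equals $\varphi_k(x,\cdot)$ outside a subset of $[0,1]$ of measure $2\gamma$.

Running (S2) with $\tilde\varphi_k$ gives vectors $\tilde w^{(k)}$ that are Lipschitz in $G$, with constants free of $n$ and $X$. Let $d_k=\max_i\mathbb E(w_i^{(k)}-\tilde w_i^{(k)})^2$. Given the earlier rounds, the differences $\xi_j^{(k)}-\tilde\xi_j^{(k)}$ are independent and centered. Their unconditional second moments are at most $C(d_{k-1}^{1/2}+\gamma)$. By (A1),
$$d_k\le d_{k-1}+C(d_{k-1}^{1/2}+\gamma).$$
Since $d_0=0$, each $d_k$ tends to zero uniformly as $\gamma\to0$.

Finally, $S_i=\operatorname{sign}(m_i+1-2U_{iL})$, where $m_i$ is a 1-Lipschitz function of $w_i$ and is independent of $U_{iL}$. Replacing $\operatorname{sign}(x)$ by $x/\gamma$ clipped to $[-1,1]$ costs $O(\gamma^{1/2})$ in $L^2$. Hence $S$ is stable. ∎

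### A2.2. Proofs

**Proof of Proposition 2.** We have $W=A\sum_k\xi^{(k)}$, so $X'W=0$. The construction is symmetric under a global sign change, and Lemma A1 gives $\mathbb E(W_iS_i)=1$. The variables $\xi_i^{(k)}$ are pairwise uncorrelated, and $(A'e)_i=e_i/(1-h_i)$. These facts give (3). ∎

**Proof of Theorem 2.** Take
$$p=\log_2(1/\kappa),\qquad L=\lfloor\log_2\{1/(C_0p\kappa)\}\rfloor .$$
For small $\kappa_0$, we have $p\ge8$, $L\ge2$ and $C_0p\kappa\le g_L\le4C_0p\kappa$. Thus $\kappa g_L\le C\kappa^2\log(1/\kappa)$.

Put $x_i=x_{i,L-1}$. By Lemma A2(b),
$$\mathbb E(w_i^2-1)_+=2\,\mathbb Ex_i+\mathbb Ex_i^2\le3\kappa g_L .$$
Together with (A2) and $\mathbb Es_j\le3g_L$, this gives $1\le\Sigma_{ii}\le1+C\kappa g_L$. Lemma A3 and (3) now yield
$$|4e'\Sigma e/n^2-V_*|\le C\kappa g_LV_* .$$

It remains to bound $\boldsymbol\tau'\Gamma\boldsymbol\tau$, which is the expectation of (A3). The first and third sums have expectations at most $C\kappa g_L\|\boldsymbol\tau\|^2$. For the second, write $m=w-(w-m)$. Since $|w_i-m_i|\le2x_i$,
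$$\mathbb E\|B'\{\boldsymbol\tau\circ(w-m)\}\|^2\le C\kappa g_L^2\|\boldsymbol\tau\|^2 .$$
By the Cauchy–Schwarz inequality and Lemma A2(a) and (c),
$$\mathbb E\sum_js_j\{B'(\boldsymbol\tau\circ w)\}_j^2\le\sum_j\|s_j\|_{L^2}\Bigl\|\sum_iB_{ij}\tau_iw_i\Bigr\|_{L^4}^2\le Cg_L\sum_{i,j}B_{ij}^2\tau_i^2\le C\kappa g_L\|\boldsymbol\tau\|^2 .$$
Hence $\|\Gamma\|\le C\kappa g_L$, and (2) completes the proof. ∎

**Proof of Theorem 3.** Choose $L$ as above but with $p=8$, so that $g_L\le C\kappa$. Run the first $L-1$ rounds unchanged. By (A5) and Lemma A2,
$$\mathbb E\max(|w_i|,b_{L-1})\le b_{L-1}+2^{-8}g_L+g_L/2\le1 .$$
By continuity, there is a constant $c_i\in[b_{L-1},1]$ such that $u_i=\max(|w_i|,c_i)$ has mean one. In the last round, round $w_i$ to $\pm c_i$, and set $S_i=\operatorname{sign}(w_i+\xi_i)$ and $W=w+A\xi$.

Then $W_iS_i=u_i+S_i\eta_i$, and $S_i\eta_i$ is conditionally centered. So $W$ is a balanced instrument and (3) holds. We have $|u_i-1|\le g_L+x_{i,L-1}$ and $\mathbb E\xi_j^2\le3g_L$. Therefore
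$$\Sigma_{ii}=1+\operatorname{Var}(u_i)+\sum_jB_{ij}^2\,\mathbb E\xi_j^2\le1+C\kappa^2 .$$
Lemma A3 gives the factor $1+C\kappa^2$.

Splitting $S_i\eta_i$ into linear and quadratic parts as in (A4) shows that $\operatorname{Var}(\sum_i\tau_iS_i\eta_i)\le C\|\boldsymbol\tau\|^2$. The vector $u$ is stable by Lemma A4. For every $\delta>0$, the Gaussian Poincaré inequality thus gives
$$\operatorname{Var}(\boldsymbol\tau'u)\le2(\Lambda^2+n\delta^2)\|\boldsymbol\tau\|^2,$$
with $\Lambda$ depending only on $\delta$ and $\kappa$. Hence $\|\Gamma\|=o(n)$. ∎

## A3. The Gaussian design and the gains from the designer

**Proof of Theorem 4.** (i) Symmetry is clear, and $\mathbb E(W_iS_i)=\pi_i\,\mathbb E|W_i|=1$. Let $R$ be the correlation matrix of $W$. Standard Gaussian variables $G_1,G_2$ with correlation $x$ satisfy
$$\mathbb E|G_1G_2|=\tfrac2\pi\{x\arcsin x+(1-x^2)^{1/2}\}.$$
Consequently,
$$\Gamma=f[R]+\operatorname{diag}(\Sigma_{ii}-\pi/2),\qquad f(x)=x\arcsin x+(1-x^2)^{1/2}-1,\tag{A6}$$
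where $f$ acts entrywise. Since $f(0)=0$ and $f'=\arcsin$, the Taylor coefficients of $f$ are nonnegative and sum to $\pi/2-1$. By the Schur product theorem, every positive entrywise power of $R$ has norm at most $\|R\|\le2\|\Sigma\|/\pi$. Hence $\|\Gamma\|\le2\|\Sigma\|$.

(ii) Taking all potential outcomes to be zero shows that the estimator vanishes almost surely when $Y=0$. Let $F$ be its value when $Y$ is the $i$th unit vector. Apply unbiasedness to the two populations whose only nonzero potential outcome is $Y_i(1)=1$ or $Y_i(0)=1$. This gives
$$\mathbb E\{F1(S_i=1)\}=1/n,\qquad\mathbb E\{F1(S_i=-1)\}=-1/n .$$
Thus $\mathbb EF^2\ge\{\mathbb E(FS_i)\}^2=4/n^2$. When $Y_i(1)=Y_i(0)=1$ and all other outcomes vanish, the variance bound reads $\mathbb EF^2\le4\Sigma_{ii}/n^2$. ∎

**Proof of Corollary 2.** We have $V_*=4\mu'\Sigma_*\mu/n^2$ and $\|\Sigma_*\|\le1/(1-\kappa)$. The first two claims follow from Theorem 4 and (2). Next,
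$$(\Sigma_*)_{ii}=\sum_j\frac{P_{ij}^2}{1-h_j}$$
is at least $(1-h_i)+h_i(1-h_i)=1-h_i^2$, and also at least $(1-h_i)/(1-\min_jh_j)$. Finally, $\operatorname{tr}\Sigma_*=n$ gives $\omega\le1$. ∎

**Proof of Theorem 5.** Theorem 1 gives $\rho^*\ge1$. Condition 1 implies $\omega\to1$, so $\rho^*\le\pi/2$ by Corollary 2. Theorem 3 gives $\rho^*\le1+C\alpha^2$ for $\alpha<\kappa_0$. For $\alpha\ge\kappa_0$, this follows from $\rho^*\le\pi/2$ after enlarging $C$.

For the third bound, use two rounds with $b_1^2=(1-\alpha)\theta$, where $\theta=1/\{2\log(8/\alpha)\}$. Each $w_i=w_i^{(1)}$ is a weighted sum of independent fair signs. Its variance $\theta_i=b_1^2\sum_jA_{ij}^2$ tends to $\theta$ uniformly in $i$. Hoeffding's inequality gives
$$\mathbb E(w_i^2-1)_+\le4\theta_ie^{-1/(2\theta_i)}=\alpha\theta/2+o(1).$$
Therefore
$$v_i=b_1^2+1-\theta_i+\mathbb E(w_i^2-1)_+\le1-\alpha\theta/2+o(1).$$
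By (A1) and (A3), $\|\Gamma\|$ is bounded. Formula (3) gives the claim.

(i) With blocks of odd size $1/\alpha$, each of the $\alpha n$ blocks contributes at least $\alpha$ to $S'HS$. Thus $S'PS\le n(1-\alpha^2)$ for every assignment, and Theorem 1 applies.

(ii) Put $r=n-K-1$, and let $\Pi$ be the centering projection. The range of $P$ is a uniformly distributed $r$-dimensional subspace of the range of $\Pi$. It therefore has the law of the range of $\Pi G$, where $G$ is an $n\times r$ standard Gaussian matrix. Each $nP_{ii}/(n-1)$ has the $\operatorname{Beta}(r/2,K/2)$ law, so Condition 1 holds almost surely. Also,
$$\max_{s\in\{-1,1\}^n}\|Ps\|\le\frac{\max_{s}\max_{\|y\|=1}(\Pi s)'Gy}{\sigma_{\min}(\Pi G)}.$$
Compare the process in the numerator with $g_1'\Pi s+n^{1/2}g_2'y$, where $g_1$ and $g_2$ are independent standard Gaussian vectors. The Sudakov–Fernique inequality bounds the expected numerator by $n(2/\pi)^{1/2}+(nr)^{1/2}$. The numerator is $n^{1/2}$-Lipschitz in $G$, so it is within $o(n)$ of its mean almost surely. The standard bound for Gaussian matrices gives $\sigma_{\min}(\Pi G)\ge n^{1/2}-r^{1/2}-o(n^{1/2})$ almost surely. Since $r/n\to1-\alpha$, Theorem 1 completes the proof. ∎

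## A4. Sampling distributions and variance estimation

**Proof of Proposition 3.** For the Gaussian design, the arcsine law gives $\Sigma_{ij}\mathbb E(S_iS_j)=R_{ij}\arcsin R_{ij}$ for $i\ne j$. By (A6), all entries of $\Sigma\circ\mathbb E(SS')-\Gamma$, including the diagonal ones, equal $1-(1-R_{ij}^2)^{1/2}$. This function of $R_{ij}$ has nonnegative Taylor coefficients, so the matrix is positive semidefinite.

For iterated rounding, the proof of Theorem 2 gives $\|\Sigma\|\le C$, $v_i\ge1-C\kappa$ and $\mathbb E(W_i-S_i)^2=\Sigma_{ii}-1\le C\kappa$. For any vector $a$,
$$\mathbb E\|H(a\circ S)\|^2\le2\|\Sigma\|\sum_ih_ia_i^2+2\sum_ia_i^2(\Sigma_{ii}-1)\le C\kappa\|a\|^2 .$$
Hence
$$a'\{\Sigma\circ\mathbb E(SS')\}a\ge(\min_iv_i)\,\mathbb E\|P(a\circ S)\|^2\ge(1-C\kappa)\|a\|^2 .$$
This is at least $a'\Gamma a$ when $\kappa_0$ is small enough.

For both designs, $\mathbb E(Y'\Sigma Y)=\mu'\Sigma\mu+\boldsymbol\tau'\{\Sigma\circ\mathbb E(SS')\}\boldsymbol\tau/4$. Compare this with (2). ∎

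### A4.1. Lemmas

Say that a sequence of random variables $F$ *concentrates* if $\mathbb E|F-\mathbb EF|\to0$.

**Lemma A5.** Let $f$ and $g$ be stable.

(a) If $\sum_i|c_i|=O(1)$ and $\max_i|c_i|\to0$, then $\sum_ic_if_i$ concentrates.

(b) Suppose $|f_i|,|g_i|\le1$ and $\sum_{i,j}|c_{ij}|=O(1)$. If the largest absolute row and column sums of $(c_{ij})$ tend to zero, then $\sum_{i,j}c_{ij}f_ig_j$ concentrates.

**Proof.** Replace $f$ and $g$ by their Lipschitz approximations, clipped to $[-1,1]$ in (b). This costs $O(\delta)$ in $L^1$. For fixed $\delta$, the resulting sum has Lipschitz constant $o(1)$, so its variance tends to zero. ∎

**Lemma A6.** Let $\zeta_i$ be independent, centered and bounded by $2$. Let $N$ be symmetric with zero diagonal, and let $F=\ell'\zeta+\sum_{i<j}N_{ij}\zeta_i\zeta_j$. For real $\theta$,
$$\bigl|\mathbb Ee^{\mathrm i\theta F}-e^{-\theta^2\operatorname{Var}(F)/2}\bigr|\le C|\theta|^3\Bigl\{\sum_i|\ell_i|^3+\|N\|(\|\ell\|^2+\|N\|_{\rm F}^2)\Bigr\}.$$

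**Proof.** Replace the $\zeta_i$ one at a time by Gaussian variables with the same variances. At step $i$, $F$ is affine in $\zeta_i$. Its slope has third absolute moment at most $C\{|\ell_i|^3+(\sum_jN_{ij}^2)^{3/2}\}$, by the sub-Gaussian moment bound. Taylor's theorem shows that the total replacement error satisfies the stated bound.

In the Gaussian case, diagonalization gives $F=\sum_l\{c_lG_l+\lambda_l(G_l^2-1)\}$ with $|\lambda_l|\le2\|N\|$. The $l$th term has log characteristic function
$$-\mathrm i\theta\lambda_l-\tfrac12\log(1-2\mathrm i\theta\lambda_l)-\frac{\theta^2c_l^2}{2(1-2\mathrm i\theta\lambda_l)}.$$
This differs from $-\theta^2(c_l^2+2\lambda_l^2)/2$ by at most $C|\theta|^3|\lambda_l|(c_l^2+\lambda_l^2)$. Sum over $l$, and use that the exponential is 1-Lipschitz on the left half-plane. ∎

### A4.2. Proof of Theorem 6

Scale the outcomes so that $\|e\|=1$. Constants may now depend on $\kappa$ and on the bound for $\|t\|$. Since $\sum_it_i=0$,
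$$\hat\tau_{\rm IV}-\tau=\frac{2T}{W'S},\qquad T=W'e+\frac12\sum_it_i(W_iS_i-1).$$
Both $\|\Sigma\|$ and $\|\Gamma\|$ are bounded. Also $e'\Sigma e$ is bounded away from zero, because $v_i\ge b_1^2$ for iterated rounding and $\omega\le1$ for the Gaussian design. Thus $\sigma^2=\operatorname{Var}(T)=n^2V/4$ is bounded above and below, and $W'S/n\to1$ in probability. For normality it suffices to show that
$$\mathbb Ee^{\mathrm i\theta T}-e^{-\theta^2\sigma^2/2}\to0\quad\text{for every real }\theta.\tag{A7}$$

*Step 1: iterated rounding.* Put $a_i=e_i/(1-h_i)$. Write $T=\sum_kT_k$, where $T_k=a'\xi^{(k)}$ for $k<L$. By (A4), $T_L$ has, given $\mathcal F_{L-1}$, the form in Lemma A6 with
$$\ell_j=\chi_jy_j+\tfrac12(1-\chi_j)w_jt_j,\qquad y=a+\tfrac12B'(t\circ m),\qquad N_{ij}=\tfrac12(t_iB_{ij}\chi_j+t_jB_{ji}\chi_i).$$
Let $V_k=\operatorname{Var}(T_k\mid\mathcal F_{k-1})$. We claim that each $V_k$ concentrates, and that the conditional error in Lemma A6 tends to zero in probability.

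For $k<L$, we have $V_k=\sum_ja_j^2s_{jk}$. The claims follow from Lemmas A4 and A5(a) and $\max_j|a_j|\to0$.

For $k=L$, $V_L$ is the sum of $\sum_js_jy_j^2$ and one quarter of the first and third sums in (A3), with $t$ in place of $\boldsymbol\tau$. Those two sums concentrate by (A1) and Lemmas A4 and A5. Moreover, $\|N\|\to0$, while $\|N\|_{\rm F}$, $\|y\|$ and $\mathbb E\|\ell\|^2$ are bounded, and $\mathbb E\sum_j|w_jt_j|^3\to0$. It remains to show that $\max_j|y_j|\to0$ in probability and that $\sum_js_jy_j^2$ concentrates.

Fix $\delta>0$, and let $\tilde m$ be a $\Lambda$-Lipschitz approximation of $m$ with error $\delta$. Since $\mathbb Em=0$ by symmetry, we may center $\tilde m$. Put $\tilde y=a+B'(t\circ\tilde m)/2$. Then $\mathbb E\|y-\tilde y\|^2\le C\delta^2$. Gaussian concentration gives
$$\|\tilde y_j\|_{L^4}^2\le C_\Lambda z_j,\qquad z_j=a_j^2+\sum_iB_{ij}^2t_i^2 .$$
By (A1), $\sum_jz_j\le C$ and $\max_jz_j\to0$. So $\mathbb E\sum_j\tilde y_j^4\to0$. As $\delta$ is arbitrary, $\max_j|y_j|\to0$ in probability.

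Next, let $\tilde s\in[0,1]^n$ be a $\Lambda'$-Lipschitz approximation of $s$ with error $\delta'$. Then
$$\mathbb E\Bigl|\sum_js_jy_j^2-\sum_j\tilde s_j\tilde y_j^2\Bigr|\le C\delta+CC_\Lambda\delta' .$$
The gradient of $\sum_j\tilde s_j\tilde y_j^2$ in $G$ has norm at most
$$\Lambda'\Bigl(\sum_j\tilde y_j^4\Bigr)^{1/2}+C\Lambda\|\tilde y\|\max_i|t_i|,$$
which tends to zero in $L^2$. Apply the Gaussian Poincaré inequality, and let $n\to\infty$, then $\delta'\to0$, then $\delta\to0$. This proves the claims.

It follows that $\mathbb E(e^{\mathrm i\theta T_k}\mid\mathcal F_{k-1})-e^{-\theta^2\mathbb EV_k/2}\to0$ in $L^1$ for each $k$. Since $L$ is fixed and $\sum_k\mathbb EV_k=\sigma^2$, conditioning successively for $k=L,\dots,1$ proves (A7).

*Step 2: the Gaussian design.* Write
$$T=F+\frac12\sum_it_i|W_i|(\epsilon_i-\pi_i),\qquad F=e'W+\frac12\sum_it_i(\pi_i|W_i|-1).$$
Given $W$, the second part of $T$ is a sum of independent centered terms. Its conditional variance concentrates by Lemma A5(a), and $\mathbb E\sum_i|t_iW_i|^3\to0$. By Lemma A6 with $N=0$, it suffices to prove that $F$ is asymptotically normal.

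Let $F_\delta$ be obtained by replacing $|x|$ by $(x^2+\delta^2)^{1/2}$. The Poincaré inequality shows that $\operatorname{Var}(F-F_\delta)\to0$ as $\delta\to0$, uniformly in $n$. Write $W=\Sigma^{1/2}G$. By Chatterjee (2009, Theorem 2.2), the total variation distance from $F_\delta$ to the normal law with the same mean and variance is at most
$$2\sqrt5\,\{\mathbb E\|\nabla F_\delta\|^4\}^{1/4}\{\mathbb E\|\nabla^2F_\delta\|^4\}^{1/4}/\operatorname{Var}(F_\delta).$$
Here $\|\nabla F_\delta\|\le C$ and $\|\nabla^2F_\delta\|\le C\max_i|t_i|/\delta\to0$. By parity, $\operatorname{Var}(F_\delta)\ge e'\Sigma e$. This proves (A7).

*Step 3: the variance estimator.* The vector $S$ is stable under both designs. For iterated rounding this is Lemma A4. For the Gaussian design, $S_i$ is a product of two signs of shifted Gaussian variables with bounded densities, and each sign can be smoothed as in that lemma.

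Let $Q=\|\Sigma^{1/2}(e+t\circ S/2)\|$. Replacing $S$ by its Lipschitz approximation changes $Q$ by $O(\delta)$ in $L^2$. The result has Lipschitz constant $O(\Lambda\max_i|t_i|)$, which tends to zero. Hence $\operatorname{Var}(Q)\to0$, and $Q^2=\mathbb EQ^2+o_P(1)$. By Proposition 3,
$$\mathbb EQ^2=e'\Sigma e+\tfrac14t'\{\Sigma\circ\mathbb E(SS')\}t\ge\sigma^2,$$
with equality when $t=0$. Finally,
$$|n\hat V^{1/2}/2-Q|\le Cn^{1/2}|\hat\tau_{\rm IV}-\tau|=O_P(n^{-1/2}).$$
Both statements about $\hat V$ follow. ∎
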